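\documentclass{amsart}
\usepackage{amssymb}

\title{Cohomological invariants of projective linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G15, 14C15, 16K50, 55R40}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\QZ}{\mathbb{Q}_p/\mathbb{Z}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\et}{\mathrm{et}}

\begin{document}

\begin{abstract}
For an odd prime $p$, we determine the $p$-primary cohomological invariants of degree four of $PGL_n$ over any field of characteristic zero. Over an algebraically closed field they all vanish. This answers in the negative a question of Reichstein and Youssin, and it extends to degree four, away from the prime $2$, Saltman's theorems on the unramified cohomology of the centre of the generic division algebra.
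\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$ and a field $k$ of characteristic zero. For a field $K$ containing $k$, put $H^d(K)=H^d(K,\QZ(d-1))$. An invariant of $PGL_n$ of degree $d$ assigns an element of $H^d(K)$ to every central simple algebra $A$ of degree $n$ over every such $K$, compatibly with isomorphisms and extension of scalars. These invariants form a group $\Inv^d(PGL_n)$. Let $p^r$ be the largest power of $p$ dividing $n$, and let $[A]\in H^2(K,\mu_{p^r})$ be the $p$-primary part of the Brauer class of $A$.

In degrees at most three, every invariant is built from $[A]$ and constants, by the work of Blinstein and Merkurjev \cite{BlM} and of Merkurjev \cite{Me16}. Whether there are other invariants is a long-standing problem; see the survey \cite{ABGV}. There is a natural place to look for them. Suppose that $k$ is algebraically closed. The group $PGL_{p^r}$ contains a non-toral elementary abelian subgroup $E$ of rank $2r$, whose torsors give the algebras
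\[
(a_1,b_1)_p\otimes\cdots\otimes(a_r,b_r)_p .
\]
The class $u_{2r}=(a_1)\cup(b_1)\cup\cdots\cup(a_r)\cup(b_r)$ is fixed by the Weyl group $Sp_{2r}(\Z/p)$ of $E$. Reichstein and Youssin \cite{RY} used $E$ to bound the essential dimension of $PGL_{p^r}$ from below by $2r$. They asked whether $PGL_{p^r}$ has a non-trivial invariant of degree $2r$ with coefficients in $\Z/p$, which would account for this bound; see also \cite{Re}.

For $r=1$ the Brauer class is such an invariant. The question makes sense at the prime $2$ as well, and Rost, Serre and Tignol \cite{RST} found such an invariant for $PGL_4$. If one admits only algebras of prime exponent, divided powers of the Brauer class give one for every $r$; see \cite{Vial, BM}. To our knowledge, no case with $p$ odd and $r\geq 2$ had been decided. We prove the following two theorems.

\begin{theorem}\label{main}
Every element of $\Inv^4(PGL_n)$ has the form
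\[
A\longmapsto c_0+c\cup[A],\qquad c_0\in H^4(k),\quad c\in H^2(k,\mu_{p^r}^{\otimes 2}).
\]
In particular, $\Inv^4(PGL_n)=0$ if $k$ is algebraically closed.
\end{theorem}

\begin{theorem}\label{symbols}
Suppose that $k$ is algebraically closed and $d\geq 3$. Then every element of $\Inv^d(PGL_n)$ vanishes on all tensor products of symbol algebras.
\end{theorem}

For $k$ algebraically closed, the norm residue theorem \cite{Vo} embeds $H^d(K,\Z/p)$ in $H^d(K)$. So the question of Reichstein and Youssin has a negative answer: $PGL_{p^2}$ has a non-zero invariant of degree four with coefficients in $\Z/p$ for no odd prime $p$. Moreover, for every $r\geq 2$, no invariant of $PGL_{p^r}$ restricts to $u_{2r}$.

Let $Z_n$ be the centre of the generic division algebra of degree $n$ over $k$. Its stable rationality is an open problem for general $n$; see \cite{Be} for the present state of this question. Saltman \cite{Sa85, Sa97} showed that unramified cohomology gives no obstruction in degrees two and three. Theorem~\ref{main} adds the next degree.

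\begin{corollary}\label{unramified}
If $k$ contains $\mu_{p^r}$, then $H^4(k)\to H^4_{\mathrm{nr}}(Z_n/k,\QZ(3))$ is bijective.
\end{corollary}

We do not treat the prime $2$, where Theorem~\ref{main} is false by \cite{RST}. Nor do we exclude invariants of degree at least five that vanish on all tensor products of symbol algebras.

The results above are deduced from a statement on Weyl group invariants. Let $T$ be the diagonal torus of $G=PGL_n$ and $W$ the Weyl group. Restriction gives a homomorphism of Chow groups
\[
\eta^*:\CH^j(BG)\to \CH^j(BT)^W .
\]

\begin{theorem}\label{chow}
If $n$ is a power of $p$, then $\eta^*\otimes\Zp$ is an isomorphism for $j=3$.
\end{theorem}

For $n=p$ and $k=\mathbb{C}$, this is contained in the computations of Vezzosi \cite{Ve} and Vistoli \cite{Vi}.

Kameko and Mimura \cite{KM} decide whether the analogue of $\eta^*$ in mod $p$ cohomology is onto without finding generators for the invariants. Instead they let the operators $1-w$, for $w\in W$, act on the stages of a spectral sequence lying between $BG$ and $BT$. An operator of the same form appears in our study of the kernel of $\eta^*$ on Chow groups. We work with the subgroups in a chain $T\subset L\subset H\subset G$, and a single element $\sigma\in W$ of order $p$ matters. A class in the kernel turns out to be the transfer of a Weyl group invariant of $L$ that lies in the image of $1-\sigma$, and so it is zero. We use none of the computations of \cite{KM}.

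Our tools are borrowed as follows. For $n=p$ the subgroup $H$ is the one used in \cite{Ve, Vi}. The lemmas of \S2 are due to Totaro \cite{To99, To14}. The derivation $\nabla$ of \S3 appears in \cite{Toda, Gu}. Invariants of degree three were related to cycles of codimension two in \cite{Pe, Me16}, and we use the analogous exact sequence in weight three, for which see \cite{Ka}.

In \S2 we introduce $L$ and $H$ and collect what we need about transfers. In \S3 we study the action of $\sigma$ on the Weyl group invariants of $L$. Theorem~\ref{chow} is proved in \S4. In \S5 we pass to Galois cohomology and obtain Theorems~\ref{main} and \ref{symbols} and Corollary~\ref{unramified}.

\section{The Weyl group and the transfer}

From now on, all Chow groups are tensored with $\Zp$. For a linear algebraic group $\Gamma$ we have $\CH^j(B\Gamma)=\CH^j(U/\Gamma)$. Here $U$ is an open subset of a representation, with complement of large codimension, on which $\Gamma$ acts freely with quasi-projective quotient \cite{To99}. We use the equivariant Chow groups of \cite{EG}. If $\Gamma$ is split, connected and reductive, then $\eta^*\otimes\Q$ is an isomorphism \cite{EG}. Hence the kernel of $\eta^*$ is the torsion subgroup.

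Let $m$ be a power of $p$, possibly $1$. For $t\geq 1$ put
\[
L_t=(GL_m)^t/\Gm ,
\]
where $\Gm$ is embedded by the same scalar in every factor. Thus $L_1=PGL_m$. Let $V_0,\dots,V_{t-1}$ be the standard representations of the factors.

For $n=pm$, we regard $L=L_p$ as the subgroup of block diagonal matrices in $G=PGL_n$, with the blocks indexed by $\Z/p$. Let $\sigma$ and $\rho$ be the block permutation matrices given by $i\mapsto i+1$ and $i\mapsto -i$. Put
\[
C=\langle\sigma\rangle,\qquad H=L\rtimes C .
\]
The element $\rho$ normalizes $L$ and $H$, and it inverts $\sigma$.

We include the proofs of the following three lemmas, in the form in which we need them.

\begin{lemma}\label{injective}
The restriction $\CH^j(BG)\to\CH^j(BH)$ is injective.
\end{lemma}

\begin{proof}
By equivariant resolution of singularities, $G/H$ has a smooth projective $G$-equivariant compactification $Z$ whose boundary $D$ is a normal crossings divisor with smooth $G$-stable components $D_i$. Let $e$ be the equivariant top Chern class of $T_Z(-\log D)$. The restriction of this bundle to $D_i$ has a trivial line subbundle, so $e$ restricts to zero on $D_i$.

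Suppose that $z\in\CH^j(BG)$ vanishes in $\CH^j(BH)=\CH^j_G(G/H)$. Then the pull-back of $z$ to $Z$ is a sum of classes pushed forward from the $D_i$, so its product with $e$ is zero. Pushing forward to $BG$ gives $\deg(e)\,z=0$. The degree of $e$ is the Euler characteristic of $G/H$, which equals $n!/(p\cdot (m!)^p)$. Both the numerator and the denominator have $p$-adic valuation $(n-1)/(p-1)$. Hence $z=0$.
\end{proof}

\begin{lemma}\label{chern}
For any linear algebraic group $\Gamma$, the group $\CH^3(B\Gamma)$ is spanned by monomials in the Chern classes of irreducible representations.
\end{lemma}

\begin{proof}
For a subvariety $Y$ of codimension $3$ in $U/\Gamma$, we have $c_3([\mathcal{O}_Y])=2[Y]$ by \cite[\S15.3]{Fu}, and $2$ is invertible. The representation ring of $\Gamma$ maps onto $K_0(U/\Gamma)$, by homotopy invariance and localization in equivariant $K$-theory.
\end{proof}

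For the rest of this section, assume that $\mu_p\subset k$. Then $\CH^*(BC)=\Zp[v]/(pv)$, where $v$ is the first Chern class of a non-trivial character. Let $\Gamma$ be a product of general linear groups, and let $\Gamma\wr C=\Gamma^p\rtimes C$. A character $\lambda$ of $\Gamma$ defines a monomial representation of $\Gamma\wr C$ of dimension $p$. We denote its top Chern class by $\nu(\lambda)$, and we write characters additively.

\begin{lemma}\label{wreath}
With this notation, the following statements hold.
\begin{itemize}
\item[(1)] For $j\leq 3$, the group $\CH^j(B(\Gamma\wr C))$ is spanned by the transfers from $\Gamma^p$, by $v^j$ and, when $j=p=3$, by the classes $\nu(\lambda)$.
\item[(2)] The class $\nu(\lambda+\mu)-\nu(\lambda)-\nu(\mu)$ is a transfer from $\Gamma^p$.
\end{itemize}
\end{lemma}

\begin{proof}
Approximate $B\Gamma$ by a product $X$ of Grassmannians, so that the group in (1) is $\CH^j_C(X^p)$. The products of Schubert cells stratify $X^p$. Such a product either has a free $C$-orbit, or is of the form $Y^p$ for a cell $Y$. In the second case it is a linear representation of $C$, and its equivariant Chow ring is generated by $v$.

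By localization, $\CH^*_C(X^p)$ is therefore spanned by transfers and by the classes $v^i[\overline{Y}{}^p]$, which have codimension $i+p\operatorname{codim}Y$. In codimension at most $3$, either $Y$ is the open cell, or $p=3$, $i=0$ and $\overline{Y}$ is a Schubert divisor. A Schubert divisor is the zero scheme of a section of the line bundle of a character $\lambda$, and then $[\overline{Y}{}^p]=\nu(\lambda)$. This proves (1).

For (2), it is enough to take $\Gamma=\Gm^2$, with $\lambda$ and $\mu$ the two projections. We may choose $X=\mathbb{P}^N\times\mathbb{P}^N$ so that $\lambda$ and $\mu$ correspond to the hyperplanes $D$ and $D'$ of the two factors. Then $\nu(\lambda+\mu)$ is the class of $(D\cup D')^p$. Apart from $D^p$ and $(D')^p$, the components of this variety are permuted freely by $C$.
\end{proof}

\section{Invariant theory}

In this section, $T$ is the diagonal torus of $L_t$ and $W=(\Sigma_m)^t$ is its Weyl group. We put
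\[
\Lambda_t=\CH^3(BT)^W .
\]

Let $x_{i,a}$, for $1\leq a\leq m$, be the Chern roots of $V_i$. Let $P=\bigoplus_j P_j$ be the ring of $W$-invariants in $\Zp[x_{i,a}]$. It is the polynomial ring on the classes $c_{j,i}=c_j(V_i)$. We abbreviate $c_{1,i}$ to $d_i$, and we consider the derivation
\[
\nabla=\sum_{i,a}\frac{\partial}{\partial x_{i,a}},\qquad
\nabla c_{j,i}=(m-j+1)\,c_{j-1,i}.
\]
The ring $\CH^*(BT)$ is generated by the differences of the $x_{i,a}$. Over it, $\Zp[x_{i,a}]$ is a polynomial ring in the single variable $x_{0,1}$, and $\nabla$ is the derivative in this variable. Therefore
\[
\Lambda_t=\operatorname{Ker}(\nabla:P_3\to P_2).
\]

\begin{lemma}\label{basis}
Suppose that $p$ divides $m$. Then $\nabla:P_3\to P_2$ is onto, and $\Lambda_t/p$ is the subspace of $P_3/p$ spanned by the elements
\[
d_id_jd_l\qquad\text{and}\qquad c_{2,i}d_j-c_{2,j}d_i .
\]
\end{lemma}

\begin{proof}
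Modulo $p$, the effect of $\nabla$ on the monomials of degree $3$ is
\[
c_{3,i}\mapsto -2c_{2,i},\qquad c_{2,i}d_j\mapsto -d_id_j,\qquad d_id_jd_l\mapsto 0 .
\]
Hence $\nabla$ is onto modulo $p$, with the stated kernel. By Nakayama's lemma it is onto. Since $P_2$ is free over $\Zp$, its kernel commutes with reduction modulo $p$.
\end{proof}

\begin{proposition}\label{onto}
The homomorphism $\eta^*:\CH^3(BL_t)\to\Lambda_t$ is onto.
\end{proposition}

\begin{proof}
If $m=1$, then $L_t=T$. So let $p$ divide $m$. For a virtual representation $M$, let $s_j(M)$ be the $j$-th power sum of its Chern roots, $s_0(M)$ being the rank. Newton's formula reads
\[
c_3=\tfrac13 s_3-\tfrac12 s_1s_2+\tfrac16 s_1^3 .
\]
So, if $s_1(M)\in pP_1$, then $c_3(M)\equiv\frac13 s_3(M)$ modulo $pP_3$. This includes the case $p=3$.

First, take $M=V_i\otimes V_j\otimes(S^2V_l^\vee-\wedge^2V_l^\vee)$, where the indices need not be distinct. The diagonal scalars act trivially, so $M$ is a virtual representation of $L_t$. Its Chern roots are the sums $x_{i,a}+x_{j,b}-2x_{l,c}$. Hence $s_1(M)\in m^2P_1$ and
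\[
s_3(M)\in -12\,d_id_jd_l+3mP_3+m^2P_3 .
\]
It follows that $c_3(M)\equiv-4\,d_id_jd_l$ modulo $p$.

Next, take $M=V_i\otimes V_j^\vee$. Then $s_1(M)=m(d_i-d_j)$ and
\[
s_3(M)=m\,s_3(V_i)-3s_2(V_i)\,d_j+3d_i\,s_2(V_j)-m\,s_3(V_j).
\]
Substitute $s_2=c_1^2-2c_2$ and $s_3=c_1^3-3c_1c_2+3c_3$. We find that $c_3(M)$ is congruent modulo $p$ to $2(c_{2,i}d_j-c_{2,j}d_i)$ plus a cubic polynomial in $d_i$ and $d_j$.

By Lemma~\ref{basis}, these Chern classes span $\Lambda_t/p$. By Nakayama's lemma they span $\Lambda_t$.
\end{proof}

For $t=p$, the element $\sigma$ acts on $P$ and on $\Lambda_p$ by shifting the index $i$.

\begin{proposition}\label{sigma}
If $y\in\Lambda_p$ satisfies $(1+\sigma+\cdots+\sigma^{p-1})y=0$, then $y\in(1-\sigma)\Lambda_p$.
\end{proposition}

\begin{proof}
The assertion holds for the $\Zp[C]$-modules $\Zp$ and $\Zp[C]$. Hence it holds for every direct summand of a permutation module. We show that $\Lambda_p$ is such a summand.

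The monomials form permutation bases of $P_2$ and $P_3$. A monomial of degree $2$ involves one or two of the indices $i$, so it is not fixed by $\sigma$. Therefore $P_2$ is free over $\Zp[C]$. The map $\nabla:P_3\to P_2$ commutes with $\sigma$. It is onto if $p$ divides $m$, by Lemma~\ref{basis}. It is also onto if $m=1$ and $p\geq 5$, because it is then a derivative in one variable and $3!$ is invertible. In these cases $P_3\cong\Lambda_p\oplus P_2$ as a $\Zp[C]$-module.

The remaining case is $m=1$, $p=3$. Put $\chi_i=d_i-d_{i+1}$, so that $\chi_0+\chi_1+\chi_2=0$. Then $\Lambda_3$ is the module of cubic forms in $\chi_0$ and $\chi_1$. It has the permutation basis
\[
\chi_0^2\chi_1,\qquad \chi_1^2\chi_2,\qquad \chi_2^2\chi_0,\qquad \chi_0\chi_1\chi_2 .\qedhere
\]
\end{proof}

\section{Chow groups of classifying spaces}

We prove Theorem~\ref{chow} by induction on $n$, passing from $PGL_m$ to $L$, then to $H$, and finally to $G=PGL_{pm}$. The first step uses the Euler class argument of Atiyah and Bott \cite{AB}.

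\begin{proposition}\label{levi}
If $\CH^3(BPGL_m)$ is torsion free, then so is $\CH^3(BL_t)$ for every $t\geq1$.
\end{proposition}

\begin{proof}
We use induction on $t$. For $t\geq 2$, the group $L_t$ acts linearly on $\operatorname{Hom}(V_0,V_1)$. The maps of corank $c$ form a single orbit $O_c$, of codimension $c^2$. Removing the orbits with $c\geq 2$ does not change the equivariant Chow group in codimension $3$. In what remains, $O_1$ is a smooth divisor. The stabilizer of a point of $O_0$ is $L_{t-1}$. So we have an exact sequence
\[
\CH^2_{L_t}(O_1)\stackrel{i_*}{\longrightarrow}\CH^3(BL_t)\longrightarrow\CH^3(BL_{t-1})\longrightarrow 0 .
\]

The stabilizer of a map $\phi\in O_1$ is an extension of the group
\[
\bigl((GL_m)^{t-2}\times GL_{m-1}\times\Gm\times\Gm\bigr)/\Gm\;\cong\;(GL_m)^{t-2}\times GL_{m-1}\times\Gm
\]
by a split unipotent group. The two factors $\Gm$ on the left act on $\operatorname{Ker}\phi$ and $\operatorname{Coker}\phi$. Hence $\CH^*_{L_t}(O_1)$ is a polynomial ring over $\Zp$. The normal bundle of $O_1$ is given by the character $\operatorname{Hom}(\operatorname{Ker}\phi,\operatorname{Coker}\phi)$, whose first Chern class is one of the polynomial generators. Since $i^*i_*$ is multiplication by this class, $i_*$ is injective. Thus $\CH^3(BL_t)$ is an extension of two torsion free groups.
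\end{proof}

Let $J\subset\CH^*(BH)$ be the image of the transfer $\tr:\CH^*(BL)\to\CH^*(BH)$. It is an ideal by the projection formula.

\begin{proposition}\label{transfer}
Assume that $\mu_p\subset k$. Then the image of $\CH^3(BG)\to\CH^3(BH)$ is contained in $J$.
\end{proposition}

\begin{proof}
A representation $M$ of $L$ defines a homomorphism
\[
f_M:H\to GL(M)\wr C .
\]
It sends $\sigma$ to $\sigma$, and it sends $g\in L$ to the $p$-tuple of operators by which the conjugates $\sigma^{-i}g\sigma^i$ act on $M$. The inverse image of $GL(M)^p$ is $L$, so $f_M^*$ carries transfers into $J$.

We claim that every irreducible representation of $H$ is pulled back along some $f_M$. Such a representation is a summand of $\Ind_L^HM$ for an irreducible representation $M$ of $L$. If $M$ is not isomorphic to its conjugate by $\sigma$, then $\Ind_L^HM$ is irreducible. It is the pull-back along $f_M$ of the direct sum of the $p$ standard representations.

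Otherwise $M$ is the external tensor product of $p$ copies of one irreducible representation $M_0$ of $GL_m$. The diagonal scalars act trivially on $M$, so the $p$-th power of the central character of $M_0$ is trivial. A character of $\Gm$ with this property is trivial. Hence we may regard $M_0$ as a representation of $L$, through the factor with index $0$. The tensor product of the $p$ standard representations of $GL(M_0)\wr C$ pulls back to an extension of $M$ to $H$. The summands of $\Ind_L^HM$ are the twists of this extension by the characters of $C$. The claim follows.

For a character $\lambda$ of $L$, put $\nu(\lambda)=c_p(\Ind_L^H\lambda)$. By the claim and Lemmas~\ref{chern} and \ref{wreath}~(1), the group $\CH^3(BH)/J$ is spanned by $v^3$ and, if $p=3$, by the classes $\nu(\lambda)$.

Now let $\rho$ act on $\CH^*(BH)$ by conjugation. It preserves $J$ and sends $v$ to $-v$, so $(1+\rho)v^3=0$. Suppose that $p=3$. By Lemma~\ref{wreath}~(2), the class $\nu(\lambda)$ is additive in $\lambda$ modulo $J$. Moreover, $\nu(\sigma\lambda)=\nu(\lambda)$ and $\rho\,\nu(\lambda)=\nu(\rho\lambda)$. Write $\lambda=k_0d_0+k_1d_1+k_2d_2$, where $k_0+k_1+k_2=0$. Then
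\[
\lambda+\rho\lambda=k_0(2d_0-d_1-d_2)=k_0(1-\sigma)(d_0-d_2),
\]
and so $(1+\rho)\nu(\lambda)\in J$.

Thus, for every odd $p$, the operator $1+\rho$ maps $\CH^3(BH)$ into $J$. Since $\rho\in G(k)$, it fixes every class restricted from $BG$. As $2$ is invertible, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chow}]
Surjectivity is the case $t=1$ of Proposition~\ref{onto}. It remains to show that $\CH^3(BPGL_n)$ is torsion free. The degree of $k(\mu_p)$ over $k$ is prime to $p$, so we may assume that $\mu_p\subset k$. There is nothing to prove for $n=1$. Let $n=pm$, and assume the result for $m$.

By Propositions~\ref{levi} and \ref{onto}, we have an isomorphism
\[
\eta^*:\CH^3(BL)\stackrel{\sim}{\longrightarrow}\Lambda_p ,
\]
which commutes with $\sigma$. Let $z\in\CH^3(BG)$ be a torsion class. By Proposition~\ref{transfer}, we can write $z|_H=\tr(y)$ with $y\in\CH^3(BL)$. Since $\CH^3(BL)$ is torsion free, the double coset formula gives
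\[
0=z|_L=(1+\sigma+\cdots+\sigma^{p-1})y .
\]
By Proposition~\ref{sigma}, we have $y=(1-\sigma)y'$ for some $y'\in\CH^3(BL)$. The transfer is invariant under $\sigma$, so $z|_H=\tr(y')-\tr(\sigma y')=0$. Lemma~\ref{injective} now shows that $z=0$.
\end{proof}

\section{The spectral sequence}

Until the proof of Theorem~\ref{main}, let $n=p^r$ with $r\geq1$, and let $G=PGL_n$. Put $X=U/G$, with $U$ as in \S2. Let $\alpha\in H^2_\et(X,\mu_n)$ be the Brauer class of the universal algebra on $X$, and let $q\in\CH^2(X)$ be the second Chern class of that algebra. In the notation of \S3, with $t=1$ and $m=n$, we have
\[
\eta^*q=2nc_2-(n-1)c_1^2 .
\]
This element is not divisible by $p$. So it generates the kernel of $\nabla:P_2\to P_1$, which has rank one, and it belongs to a basis of $\CH^2(BT)$.

We write $H^{a,b}$ for motivic cohomology, and $\mathcal{H}^4$ for the Zariski sheaf associated with $H^4_\et(-,\QZ(3))$.

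\begin{proposition}\label{etale}
The map $H^4_\et(X,\QZ(3))\to H^0(X,\mathcal{H}^4)$ is onto.
\end{proposition}

\begin{proof}
By the norm residue theorem, in its Beilinson--Lichtenbaum form \cite{Vo}, the motivic complex $\QZ(3)$ is the truncation in degrees at most $3$ of the direct image of the corresponding \'etale sheaf. This gives an exact sequence
\[
H^4_\et(X,\QZ(3))\to H^0(X,\mathcal{H}^4)\to H^{5,3}(X,\QZ)\to H^5_\et(X,\QZ(3)).
\]
We show that its last map is injective.

By Theorem~\ref{chow}, the group $H^{6,3}(X,\Zp)=\CH^3(BG)$ is torsion free. Hence $H^{5,3}(X,\Q)$ maps onto $H^{5,3}(X,\QZ)$. Up to an affine bundle, $U/T\to X$ is a bundle of flag varieties. So $H^{5,3}(X,\Q)$ injects into the $W$-invariants of
\[
H^{5,3}(U/T,\Q)=\CH^2(BT)\otimes k^\times\otimes\Q .
\]
The equality holds by the projective bundle formula, because $H^{5,3}$ and $H^{3,2}$ of a field vanish. These invariants are $q\otimes k^\times\otimes\Q$. Therefore every element of $H^{5,3}(X,\QZ)$ has the form $q\cup a$, with
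\[
a\in k^\times\otimes\QZ=H^1(k,\QZ(1)).
\]
The \'etale class of $q\cup a$ restricts on $U/T$ to the element $\eta^*q\otimes a$ of the direct summand $\CH^2(BT)\otimes H^1(k,\QZ(1))$. Since $\eta^*q$ belongs to a basis, this element vanishes only for $a=0$.
\end{proof}

\begin{proposition}\label{generators}
Every element of $H^4_\et(X,\QZ(3))$ has the form
\[
c_0+c\cup\alpha+\zeta\cup q,
\]
where $c_0\in H^4(k)$, $c\in H^2(k,\mu_n^{\otimes2})$ and $\zeta\in H^0(k,\QZ(1))$.
\end{proposition}

\begin{proof}
Consider first the Serre spectral sequence of the fibration
\[
BGL_n(\mathbb{C})\to BG(\mathbb{C})\to K(\Z,3)
\]
with coefficients in $\Zp$. In degrees at most $7$, the base has cohomology only in degrees $0$ and $3$. Comparison with the maximal torus shows that $d_3$ is $\nabla$ times the fundamental class \cite{Gu}. Since $\nabla c_1=n$ and $\nabla c_2=(n-1)c_1$, the groups $H^j(BG(\mathbb{C}),\Zp)$ for $j=1,\dots,5$ are
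\[
0,\qquad 0,\qquad \Z/n,\qquad \Zp\,q,\qquad 0 .
\]
The group in degree $3$ is generated by the Bockstein of $\alpha$. By the comparison theorem, the groups $H^j_\et(X_{\bar k},\QZ(3))$ for $j=0,\dots,4$ are therefore
\[
\QZ(3),\qquad 0,\qquad \mu_n^{\otimes2}\cdot\alpha,\qquad 0,\qquad \QZ(1)\cdot q .
\]

In the Hochschild--Serre spectral sequence of $X_{\bar k}\to X$, the terms of total degree $4$ are thus
\[
E_2^{4,0}=H^4(k),\qquad E_2^{2,2}=H^2(k,\mu_n^{\otimes2}),\qquad E_2^{0,4}=H^0(k,\QZ(1)).
\]
The classes $\alpha$ and $q$ are defined over $k$. So the elements of these three groups are represented by $c_0$, $c\cup\alpha$ and $\zeta\cup q$, respectively.
\end{proof}

We need two general facts from \cite{GMS}. An invariant is determined by its value on the generic fibre of $U\to X$. Also, its value on an Azumaya algebra over a smooth variety is unramified on that variety, and specializes at each point to its value on the fibre.

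\begin{proof}[Proof of Theorem~\ref{main}]
Let $I\in\Inv^4(PGL_n)$. For $n=1$ the invariant is constant. For $n=p^r$ with $r\geq 1$, its generic value lies in $H^0(X,\mathcal{H}^4)$. By Propositions~\ref{etale} and \ref{generators}, this value is the image of a class $c_0+c\cup\alpha+\zeta\cup q$. The last term vanishes at the generic point, because $q$ is represented by a cycle of codimension $2$. Hence $I(A)=c_0+c\cup[A]$ for all $A$.

In general, write $n=p^rs$. By the case just treated, there are $c_0$ and $c$ such that $I(M_s(B))=c_0+c\cup[B]$ for all algebras $B$ of degree $p^r$. An algebra $A$ of degree $n$ over $K$ is a tensor product of algebras of degrees $p^r$ and $s$. It therefore takes the form $M_s(B)$ over some finite extension $K'$ of degree prime to $p$. The restriction $H^4(K)\to H^4(K')$ is injective, so $I(A)=c_0+c\cup[A]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{symbols}]
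We use induction on the number of symbol algebras in the product, for all $n$ and all $d\geq3$ at once. For the empty product the value comes from $H^d(k)=0$. The case $d=4$ follows from Theorem~\ref{main}, so we may assume that $d\neq4$.

Let $I\in\Inv^d(PGL_n)$, let $N$ divide $n$, and let $B$ be an algebra of degree $n/N$ over a field $K$. The algebra $(x,y)_N\otimes B$ is an Azumaya algebra over $K[x^{\pm1},y^{\pm1}]$. So the value of $I$ on it is unramified on $\Gm^2$. By homotopy invariance and localization for cycle modules \cite{Ro}, there is a unique expression
\[
I((x,y)_N\otimes B)=I_0(B)+\{x\}\,I_1(B)+\{y\}\,I_1'(B)+\{x,y\}\,I_2(B)
\]
with coefficients in $H^*(K)$. By uniqueness, these coefficients are invariants of $PGL_{n/N}$. Specializing at $y=1$ gives $I(M_N(B))=I_0(B)+\{x\}\,I_1(B)$, and hence $I_1(B)=0$. In the same way $I_1'(B)=0$. Specializing at $(a,b)$, we obtain
\[
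I((a,b)_N\otimes B)=I_0(B)+\{a,b\}\,I_2(B).
\]

Now let $B$ be a tensor product of fewer symbol algebras. The invariant $I_0$ has degree $d$, so $I_0(B)=0$ by induction. The invariant $I_2$ has degree $d-2$. If $d\geq5$, then $I_2(B)=0$ by induction. If $d=3$, then $I_2=0$, because a connected group over an algebraically closed field has no non-zero invariant of degree one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{unramified}]
The field $Z_n$ is stably isomorphic to the function field of a classifying variety of $PGL_n$. By a theorem of Rost \cite{Me02}, its unramified cohomology is the group of those invariants whose values over every field are unramified over $k$. Let $I(A)=c_0+c\cup[A]$ be such an invariant, and write $n=p^rs$. Evaluate $I$ on $M_s((x,y)_{p^r})$ over $k(x,y)$. The residue along $y=0$ is zero, and so is its residue along $x=0$. Up to sign, this iterated residue is the image of $c$ under the injection
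\[
H^2(k,\mu_{p^r}^{\otimes2})\cong H^2(k,\mu_{p^r})\subset \operatorname{Br}(k).
\]
Hence $c=0$, and $I$ is constant. Finally, $c_0$ is recovered as the value of $I$ on the matrix algebra over $k$.
\end{proof}

\begin{remark}
The assumption that $p$ is odd enters in Lemma~\ref{chern}, in Lemma~\ref{basis} and Proposition~\ref{onto}, in the freeness of $P_2$, and in the averaging over $\rho$. For $p=2$ the monomial $d_0d_1$ is fixed by $\sigma$, and $\rho$ is trivial.
\end{remark}

\end{document}
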